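# The Dieker–Yakir conjecture and fractional Brownian motion seen from its maximum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Dieker–Yakir conjecture on the discretisation error of Pickands constants for every Hurst index $H\in(0,1)$ and in every dimension. We identify the leading constant and obtain a power-saving remainder. In the same generality we prove that fractional Brownian motion has a scaling limit at its maximum, find the limit law of the discretisation error of the maximum, and obtain exact persistence asymptotics. All these results follow from one stability theorem for Gaussian fields conditioned to stay below a wall.

## 1. Introduction

Fix $d\ge1$ and $H\in(0,1)$. Let $B$ be the continuous centred Gaussian field on $\mathbb R^d$ with covariance
$$K(s,t)=\tfrac12\big(|s|^{2H}+|t|^{2H}-|s-t|^{2H}\big).$$
Put $Z(t)=\sqrt2B(t)-|t|^{2H}$. The Pickands constant and its discrete version are
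$$\mathcal H=\lim_{T\to\infty}T^{-d}\,\mathbb E\sup_{[0,T]^d}e^{Z},\qquad \mathcal H^\delta=\lim_{T\to\infty}T^{-d}\,\mathbb E\max_{[0,T]^d\cap\delta\mathbb Z^d}e^{Z}.$$
They lie in $(0,\infty)$, and $\mathcal H^\delta\to\mathcal H$ as $\delta\downarrow0$. This is classical [13], and Dębicki, Hashorva and Michna [6] proved the convergence for general random fields. Since $\mathcal H$ is computed by simulating $\mathcal H^\delta$, one wants to know the error.

### Previous results

The following results are for $d=1$ unless stated otherwise.

*Pickands constants.* Dieker and Yakir [7, Conjecture 1] conjectured that $\delta^{-H}(\mathcal H-\mathcal H^\delta)$ has a limit in $(0,\infty)$. Bisewski and Jasnovidov [3] proved this for $H=1/2$ and disproved it in the degenerate case $H=1$. They obtained the upper bounds $O(\delta^H)$ for $H<1/2$ and $O(\delta^H|\log\delta|^{1/2})$ for $H>1/2$. They also predicted that the answer is governed by the behaviour of $B$ near its maximum.

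*The maximum.* For Brownian motion, Asmussen, Glynn and Pitman [1] found the limit law of the error made by maximising over a grid of mesh $1/n$. For other $H$, Borovkov, Mishura, Novikov and Zhitlukhin [4] bounded the mean error by $O(n^{-H}\sqrt{\log n})$. Mönch [11] recently proved that $B$ has a scaling limit at its maximum when $H<1/2$. His proof uses positive association properties of that range.

*Persistence.* Molchan [12] proved that $\mathbb P(B\le1\text{ on }[0,T])=T^{H-1+o(1)}$. For a centred ball of radius $T$ in $\mathbb R^d$ he obtained $T^{-d+o(1)}$. For $H<1/2$, Mönch [11] sharpened the first result to $(\mathrm{const}+o(1))T^{H-1}$. For $H>1/2$, the best bounds [2] differ by a factor $(\log T)^{1/(2H)}$.

### New results

Throughout, $c,C$ denote positive constants that depend on $H$ and $d$ and may change from line to line.

**Theorem 1.** For every $d\ge1$ and $H\in(0,1)$,
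$$\mathcal H-\mathcal H^\delta=\sqrt2\,\beta\,\mathcal H\,\delta^H\big(1+O(\delta^{c})\big)\qquad(\delta\downarrow0),$$
where $\beta\in(0,\infty)$ is the constant in Theorem 2(c).

Let $D=[0,1]^d$, and let $\tau$ be the maximiser of $B$ on $D$. It is almost surely unique [10, Lemma 2.6]. Put
$$X_r(t)=r^{-H}\big(B(\tau+rt)-B(\tau)\big).$$
We use the weighted norms
$$\|f\|_\kappa=\sup_{t\ne0}\frac{|f(t)|}{\omega_\kappa(t)},\qquad \omega_\kappa(t)=\max\big(|t|^{H-\kappa},|t|^{H+\kappa}\big).$$

**Theorem 2.** For every $d\ge1$ and $H\in(0,1)$ there are $\kappa>0$ and a continuous random field $\mathcal R$ with the following properties.

(a) As $R\to\infty$, the law of $B$ given $\{B(t)\le0\text{ for }1/R\le|t|\le R\}$ converges to that of $-\mathcal R$. The field $\mathcal R$ is $H$-self-similar, is strictly positive away from $0$, and tends to infinity at infinity.

(b) For $r\le1/4$ there is a coupling in which $\mathcal R$ is independent of $\tau$ and $\mathbb E\|X_r+\mathcal R\|_\kappa\le Cr^c$.

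(c) Let $U$ be uniform on $[0,1)^d$ and independent of $\mathcal R$, and put
$$V=\min_{k\in\mathbb Z^d}\mathcal R(k+U),\qquad\beta=\mathbb EV.$$
Then $0<\beta<\infty$. The variable
$$\Delta_n=n^H\Big(\max_DB-\max_{D\cap n^{-1}\mathbb Z^d}B\Big)$$
can be coupled with $V$ so that $\mathbb E|\Delta_n-V|\le Cn^{-c}$.

For Brownian motion on the line, [1] gives $\beta=-\zeta(1/2)/\sqrt{2\pi}$. Theorem 1 then returns the constant $-\zeta(1/2)/\sqrt\pi$ found in [3].

**Theorem 3.** Let $d\ge1$ and $H\in(0,1)$, and let $\mathcal C\subset\mathbb R^d$ be a closed cone with vertex $0$. There are $\theta\ge0$ and $A\in(0,\infty)$ such that
$$\mathbb P\big(B(t)\le1\text{ for all }t\in\mathcal C,\ |t|\le T\big)=A\,T^{-\theta}\big(1+O(T^{-c})\big).$$
The law of $B$ given this event converges as $T\to\infty$. In particular, by [12], for $d=1$ and every $H\in(0,1)$,
$$\mathbb P(B\le1\text{ on }[0,T])=A_H\,T^{H-1}\big(1+O(T^{-c})\big).$$

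The method also gives exact persistence asymptotics for many non-Markov stationary processes.

**Theorem 4.** Let $\Xi$ be a continuous centred stationary Gaussian process on $\mathbb R$ whose covariance is at least $a_1e^{-a_2|x|}$ for some $a_1,a_2>0$. Suppose it has a spectral density $\rho$ that extends to a zero-free holomorphic function on a strip around $\mathbb R$, with $\rho'/\rho$ bounded there. Then for every $\ell\ge0$ there are $\theta\ge0$ and $A,c>0$ such that
$$\mathbb P(\Xi\le\ell\text{ on }[0,S])=A\,e^{-\theta S}\big(1+O(e^{-cS})\big).$$

This covers the Matérn processes, for which $\rho\propto(1+\lambda^2)^{-\nu}$ with $\nu>1/2$. It also covers the covariances $\operatorname{sech}^a(x/2)$, $a>0$, which arise from random polynomials and the heat equation. For these, $\rho\propto\Gamma(a/2+i\lambda)\Gamma(a/2-i\lambda)$.

### Method

Each theorem concerns a Gaussian field conditioned to stay below a nonnegative function, which we call a wall. Theorem 10 says that changing the wall at very small and very large scales has a polynomially small effect at scale one, uniformly over all walls.

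We prove this by driving two Langevin dynamics with the same noise, as Funaki and Spohn [8] did for gradient interfaces. We measure their difference in a weighted norm, in the spirit of Combes–Thomas [5] and Helffer–Sjöstrand [9]. The key point is that the inverse covariance remains coercive after multiplication by a small power of $|t|$. No Markov property or correlation inequality is needed.

## 2. A weighted inequality for the covariance

Let $\mathbb T=\mathbb R^d\setminus\{0\}$. For finitely supported $a,a':\mathbb T\to\mathbb R$, put
$$q_\sigma(a,a')=\sum_{s,t}a_sa'_t\Big(\frac{|s|}{|t|}\Big)^\sigma K(s,t),\qquad|a|_K=q_0(a,a)^{1/2}.$$

**Lemma 5.** There is $\kappa_0\in(0,\min(H,1-H))$ such that, for $|\sigma|\le\kappa_0$,
$$|q_\sigma(a,a')-q_0(a,a')|\le\tfrac12|a|_K|a'|_K.$$

*Proof.* We start from the spectral representation
$$K(s,t)=c\int_{\mathbb R^d}(e^{is\cdot x}-1)(e^{-it\cdot x}-1)|x|^{-d-2H}\,dx.\tag{1}$$
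Let $(Y_j)$ be a real orthonormal basis of spherical harmonics on $S^{d-1}$, with degrees $\ell_j$. For $d=1$ there are two, of degrees $0$ and $1$. Put $\nu=d/2-1$. The plane wave formula gives, for unit vectors $v$,
$$\int_{S^{d-1}}(e^{irv\cdot w}-1)Y_j(w)\,dw=(2\pi)^{d/2}i^{\ell_j}g_{\ell_j}(r)Y_j(v),$$
where
$$g_\ell(r)=r^{-\nu}J_{\nu+\ell}(r)-\frac{\mathbf 1_{\{\ell=0\}}}{2^\nu\Gamma(\nu+1)}.$$
Parseval's identity on the sphere turns (1) into
$$K(s,t)=c\sum_jY_j\Big(\frac s{|s|}\Big)Y_j\Big(\frac t{|t|}\Big)\int_0^\infty g_{\ell_j}(r|s|)\,g_{\ell_j}(r|t|)\,r^{-2H-1}\,dr.$$
This converges absolutely, by Cauchy–Schwarz and the case $s=t$.

We have $|g_\ell(r)|\le C_\ell\min(r,1)$. For $0<\operatorname{Re}z<1$, Weber's integral [14, (10.22.43)] gives
$$G_\ell(z):=\int_0^\infty g_\ell(r)r^{-z-1}\,dr=2^{-z-\nu-1}\frac{\Gamma((\ell-z)/2)}{\Gamma((\ell+d+z)/2)}.$$
For $\ell=0$, the subtracted constant continues Weber's formula across the pole at $z=0$.

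Let $|\sigma|<\min(H,1-H)$. Apply Plancherel's theorem in $L^2(dr/r)$ to $g_\ell(r|s|)r^{-H+\sigma}$ and $g_\ell(r|t|)r^{-H-\sigma}$. This yields
$$q_\sigma(a,a')=c\sum_j\int_{\mathbb R}\hat a_j(\lambda)\,\overline{\hat a'_j(\lambda)}\;P_{\ell_j}(\sigma,\lambda)\,d\lambda,\tag{2}$$
where
$$\hat a_j(\lambda)=\sum_ta_t|t|^{H+i\lambda}Y_j(t/|t|),\qquad P_\ell(\sigma,\lambda)=G_\ell(H-\sigma+i\lambda)\,G_\ell(H+\sigma-i\lambda).$$

Stirling's formula for the digamma function gives
$$G_\ell'(z)/G_\ell(z)=-\log(1+\ell+|\operatorname{Im}z|)+O(1),$$
uniformly in $\ell$ and on closed substrips of $0<\operatorname{Re}z<1$. The two logarithms cancel in $\partial_\sigma\log P_\ell$, so this derivative is bounded uniformly in $\ell$, $\lambda$ and small $\sigma$. Also $P_\ell(0,\lambda)=|G_\ell(H+i\lambda)|^2>0$.

Hence $|P_\ell(\sigma,\lambda)-P_\ell(0,\lambda)|\le\frac12P_\ell(0,\lambda)$ for all small $|\sigma|$. Cauchy–Schwarz in (2) finishes the proof. ∎

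Applied to point masses, Lemma 5 gives
$$|K(s,t)|\le\tfrac32|s|^{H-\sigma}|t|^{H+\sigma}\qquad(|\sigma|\le\kappa_0).\tag{3}$$
For finite $F\subset\mathbb T$, the matrix $K_F=(K(s,t))_{s,t\in F}$ is positive definite by (1). For $u\in\mathbb R^F$, put
$$N_\sigma(u)=\max_{t\in F}|t|^{\sigma-H}|u_t|.$$

**Lemma 6.** For every finite $F\subset\mathbb T$, $u\in\mathbb R^F$ and $|\sigma|\le\kappa_0$,
$$\sum_{t\in F}|t|^{2\sigma}u_t\,(K_F^{-1}u)_t\ge\tfrac29N_\sigma(u)^2.$$

*Proof.* Put $a_t=|t|^\sigma(K_F^{-1}u)_t$. Then $|s|^\sigma u_s=q_\sigma(\mathbf 1_{\{s\}},a)$, so $N_\sigma(u)\le\frac32|a|_K$. The left side of the claim equals $q_\sigma(a,a)$, which is at least $\frac12|a|_K^2$. ∎

## 3. Conditioning below a wall

For $0<\kappa\le\kappa_0$, let $\mathbb B_\kappa$ be the space of continuous $f$ on $\mathbb T$ such that $f/\omega_\kappa\to0$ at $0$ and at infinity. It is a separable Banach space under $\|\cdot\|_\kappa$. We set $f(0)=0$. By scaling,
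$$\mathbb E\sup_{2^k\le|t|\le2^{k+1}}B(t)^2/\omega_\kappa(t)^2\le C2^{-2\kappa|k|}\qquad(k\in\mathbb Z).$$
So $B\in\mathbb B_\kappa$ almost surely, and $\mathbb E\|B\|_\kappa^2<\infty$.

Let $\mathcal W_{p,\kappa}$ be the $L^p$-Wasserstein distance on $\mathbb B_\kappa$. It is complete, and it is lower semicontinuous under weak convergence.

A *wall* is any function $b:\mathbb T\to[0,\infty]$. The set $\{f\le b\}$ is closed in $\mathbb B_\kappa$. Call $b$ *regular* if $\mathbb P(B\le b)>0$, and in that case let $\mu_b$ be the law of $B$ given $B\le b$. **Constants below may depend on $\kappa$, but never on the wall.**

Fix a unit vector $e$. Put $\xi=B(e)+B(-e)$ and $\phi(t)=\mathbb E[\xi B(t)]$. By concavity,
$$\phi(t)\ge1+|t|^{2H}-(1+|t|^2)^H.$$
The right side vanishes at $0$ and increases strictly with $|t|$. Thus
$$\phi>0\text{ on }\mathbb T,\qquad\inf_{|t|\ge1}\phi(t)>0.\tag{4}$$
The Cameron–Martin formula states that, for measurable $\Psi\ge0$ and $y\in\mathbb R$,
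$$\mathbb E\,\Psi(B+y\phi)=\mathbb E\big[e^{y\xi-y^2\mathbb E\xi^2/2}\,\Psi(B)\big].\tag{5}$$

**Lemma 7 (raising the wall).** For each $\kappa\in(0,\kappa_0]$ there is a function $\psi\ge c\,\omega_{\kappa/2}$ such that, for every regular wall $b$ and every $y>0$,
$$\mathcal W_{2,\kappa}(\mu_b,\mu_{b+y\psi})\le Cy.$$

*Proof.* For $k\in\mathbb Z$, put
$$h_k(t)=2^{kH}\phi(2^{-k}t)=2^{-kH}\big(K(t,2^ke)+K(t,-2^ke)\big).$$
We first show that, if $b=\infty$ outside a finite set, then
$$\mathcal W_{2,\kappa}(\mu_b,\mu_{b+yh_k})\le12\,y\,2^{-\kappa|k|}.\tag{6}$$

*Step 1: finite-dimensional marginals.* Let $F\subset\mathbb T$ be a finite set containing $\{b<\infty\}$ and $\pm2^ke$. Let $h$ be the restriction of $yh_k$ to $F$, and put $a=K_F^{-1}h$. Thus $a$ equals $y2^{-kH}$ at $\pm2^ke$ and vanishes elsewhere. Choose $\sigma=\pm\kappa$ with $k\sigma=-\kappa|k|$, so that
$$\Lambda:=\sum_t|a_t||t|^{H+\sigma}=2y\,2^{-\kappa|k|}.$$

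For $j\ge1$, let $\Phi(x)=j\sum_{t\in F}(x_t-b(t))_+^2$. Consider the following equations in $\mathbb R^F$, driven by the same Brownian motion $W$:
$$dx=-\big(K_F^{-1}x+\nabla\Phi(x)\big)\,ds+\sqrt2\,dW,$$
$$dx'=-\big(K_F^{-1}x'+a+\nabla\Phi(x')\big)\,ds+\sqrt2\,dW.$$
The drifts are Lipschitz. The invariant laws $\pi_j$ and $\pi_j'$ have densities proportional to
$$e^{-\frac12x\cdot K_F^{-1}x-\Phi(x)}\qquad\text{and}\qquad e^{-\frac12(x+h)\cdot K_F^{-1}(x+h)-\Phi(x)}.$$
Start the processes in these laws, independently of $W$.

The difference $u=x'-x$ is differentiable in time. Since $\Phi$ is a sum of convex functions of single coordinates,
$$u_t\big(\partial_t\Phi(x')-\partial_t\Phi(x)\big)\ge0\quad\text{for each }t\in F.$$
These inequalities survive multiplication by $|t|^{2\sigma}$. Lemma 6 therefore gives
$$\frac12\frac d{ds}\sum_t|t|^{2\sigma}u_t^2\le-\frac29N_\sigma(u)^2+\Lambda N_\sigma(u)\le-\frac19N_\sigma(u)^2+\frac94\Lambda^2.$$
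Integrating and taking expectations,
$$\limsup_{S\to\infty}\frac1S\int_0^S\mathbb E\,N_\sigma(u(s))^2\,ds\le\frac{81}4\Lambda^2.$$
At each time, $(x,x')$ is a coupling of $\pi_j$ and $\pi_j'$. So their $L^2$-Wasserstein distance for the norm $N_\sigma$ is at most $\frac92\Lambda$.

As $j\to\infty$, the laws of $x$ and $x'+h$ converge to the $F$-marginals of $\mu_b$ and $\mu_{b+yh_k}$. By (3), $N_\sigma(h)\le\frac32\Lambda$. These marginals are therefore at distance at most $6\Lambda$.

*Step 2: path space.* Let $F$ increase to a dense subset of $\mathbb T$. Using conditional laws, extend each optimal coupling of the $F$-marginals to a coupling of $\mu_b$ and $\mu_{b+yh_k}$. These couplings have fixed marginals, so they are tight. Since $\max_F|u|/\omega_\kappa\le N_\sigma(u)$, any limit point proves (6), by lower semicontinuity and monotone convergence.

*Step 3: summing over scales.* By (3), $\|h_k\|_\kappa\le3\cdot2^{-\kappa|k|}$. Hence
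$$\psi=\sum_{k\in\mathbb Z}2^{\kappa|k|/2}h_k$$
converges. For $2^k\le|t|<2^{k+1}$, the $k$-th term and (4) give $\psi(t)\ge c\,\omega_{\kappa/2}(t)$.

Suppose first that $\{b<\infty\}$ is finite. Add the terms of $y\psi$ to the wall one at a time. By (6), the total distance moved is at most $12y\sum_k2^{-\kappa|k|/2}$. The conditioned laws converge in total variation to $\mu_{b+y\psi}$, because the finitely many constrained coordinates have a density. This proves the lemma for such $b$.

Now let $b$ be any regular wall. By the Lindelöf property, countably many of the constraints already determine both $\{f\le b\}$ and $\{f\le b+y\psi\}$. Impose the first $n$ of them and let $n\to\infty$. Both conditioned laws converge in total variation, and the bound passes to the limit. ∎

**Lemma 8 (uniform moments).** For each $\kappa\in(0,\kappa_0]$ and every regular wall $b$,
$$\int\|f\|_\kappa^2\,d\mu_b\le C.$$

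*Proof.* Since $\|B\|_{\kappa/2}<\infty$, we can fix $y$ with $\mathbb P(B\le y\psi)\ge\frac12$. As $b\ge0$, the measure $\mu_{b+y\psi}$ is at most twice the law of $B$. Now apply Lemma 7. ∎

From now on $\kappa=\kappa_0$, and we write $\|\cdot\|=\|\cdot\|_\kappa$ and $\mathcal W=\mathcal W_{1,\kappa}$.

If $b'\le b$ are regular, then $\mu_{b'}$ is $\mu_b$ conditioned on $\{f\le b'\}$. A maximal coupling, Cauchy–Schwarz and Lemma 8 give
$$\mathcal W(\mu_b,\mu_{b'})\le C\big(1-\mu_b(f\le b')\big)^{1/2}.\tag{7}$$
Note also that the scaling $S_rf(t)=r^{-H}f(rt)$ maps $\mu_b$ to $\mu_{S_rb}$.

**Lemma 9 (distance from the wall).** For every regular wall $b$ and all $r,x>0$,
$$\mu_b\Big(\inf_{|t|\ge r}\big(b(t)-f(t)\big)<x\Big)\le Cxr^{-H}.$$

*Proof.* By scaling, take $r=1$. For $0<y\le1$, formula (5), the inequality $e^z\ge1+z$ and Lemma 8 give
$$\mu_b(f\le b-y\phi)=\mathbb E\big[e^{y\xi-y^2\mathbb E\xi^2/2}\mid B\le b\big]\ge1-Cy.$$
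For $y>1$ this bound is trivial once $C\ge1$. Now use (4). ∎

**Theorem 10 (stability).** Let $R\ge2$ and $\eta\ge0$. Suppose the regular walls $b,b'$ satisfy
$$b\le b'+\eta\quad\text{and}\quad b'\le b+\eta\qquad\text{on }\{1/R\le|t|\le R\}.\tag{8}$$
Then
$$\mathcal W(\mu_b,\mu_{b'})\le C\big(R^{-\kappa/8}+(\eta R^H)^{1/2}\big).$$

*Proof.* Let $b^R$ equal $b$ on the annulus in (8) and $\infty$ elsewhere. Put $y=R^{-\kappa/8}$. Outside the annulus,
$$b+y\psi\ge cy\,\omega_{\kappa/2}\ge cR^{\kappa/8}\omega_{\kappa/4}.$$
Lemma 8 with exponent $\kappa/4$, together with Chebyshev's inequality, gives
$$\mu_{b^R+y\psi}(f\le b+y\psi)\ge1-CR^{-\kappa/4}.$$
Compare successively $\mu_b$, $\mu_{b+y\psi}$, $\mu_{b^R+y\psi}$ and $\mu_{b^R}$. Lemma 7 handles the first and last steps, and (7) handles the middle one. Thus
$$\mathcal W(\mu_b,\mu_{b^R})\le CR^{-\kappa/8},$$
and likewise for $b'$.

Let $b''=\min(b^R,(b')^R)$. By (8) and Lemma 9, both $\mu_{b^R}$ and $\mu_{(b')^R}$ give mass at least $1-C\eta R^H$ to $\{f\le b''\}$. We may assume this number is positive, since otherwise the claim follows from Lemma 8. By (7), both measures are within $C(\eta R^H)^{1/2}$ of $\mu_{b''}$. ∎

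### Arbitrary walls

For any wall $b$, the wall $b^R$ is regular. Indeed, for large $y$ we have $B-y\phi\le0$ on the annulus with positive probability, and by (5) the laws of $B-y\phi$ and $B$ are equivalent. Theorem 10 therefore allows us to define
$$\mu_b=\lim_{R\to\infty}\mu_{b^R}\quad\text{in }\mathcal W.$$
This agrees with the earlier definition when $b$ is regular.

Lemma 8 and Theorem 10 extend to all walls by taking limits. So do Lemma 9 and the identity $\mu_b(f\le b)=1$: apply the portmanteau theorem on a fixed annulus, then let the annulus grow. The scaling relation extends because $S_r(b^R)$ and $S_rb$ agree on annuli that exhaust $\mathbb T$.

We also need an approximation by lattices. Let $b$ be a finite continuous wall, and let $\varepsilon>0$. Let $b_j$ equal $b$ on $\varepsilon2^{-j}\mathbb Z^d$ and $\infty$ elsewhere. Then
$$\mathcal W(\mu_{b_j},\mu_b)\to0\qquad(j\to\infty).\tag{9}$$
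Indeed, for fixed $R$ the events $\{f\le b_j^R\}$ decrease to $\{f\le b^R\}$, by continuity. By (7) and Theorem 10, the upper limit in (9) is at most $CR^{-\kappa/8}$ for every $R$.

**Proof of Theorem 2(a).** Let $-\mathcal R$ have law $\mu_0$, the measure of the zero wall. The convergence holds by definition. Self-similarity follows from $S_r0=0$. Lemma 9 gives
$$\mathbb P\Big(\inf_{|t|\ge r}\mathcal R(t)<x\Big)\le Cxr^{-H}.$$
Letting $x\downarrow0$ gives strict positivity, and letting $r\to\infty$ gives divergence at infinity. ∎

It follows that $0<V\le C\|\mathcal R\|$ almost surely, so $0<\beta<\infty$.

## 4. Pickands constants

For $G:\mathbb R^d\to(-\infty,\infty]$, $u\in\mathbb R^d$ and $R\ge\sqrt d$, put
$$m(G,u)=\inf_{t\in\mathbb Z^d+u}G(t),\qquad m_R(G,u)=\min_{t\in\mathbb Z^d+u,\ |t|\le R}G(t).$$

**Lemma 11.** Let $G\ge0$ and $u$ be random, with any dependence. Suppose that $M=m_{\sqrt d}(G,u)$ satisfies $\mathbb EM^2\le C$, and that
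$$\mathbb P\Big(\inf_{|t|>R}G(t)<x\Big)\le CxR^{-H}\quad\text{for all }x>0.$$
Then $0\le m\le m_R\le M$ and $\mathbb E(m_R-m)\le CR^{-H/3}$.

*Proof.* If $m<m_R$, then $\inf_{|t|>R}G<M$. This event has probability at most $C(x^{-2}+xR^{-H})$ for every $x>0$. Take $x=R^{H/3}$ and apply Cauchy–Schwarz. ∎

**Proof of Theorem 1.**

*Step 1: an exact identity.* The Cameron–Martin formula and stationarity of increments give, for measurable $\Psi\ge0$,
$$\mathbb E\big[e^{Z(s)}\,\Psi\big(Z(s+\cdot)-Z(s)\big)\big]=\mathbb E\,\Psi(Z).$$
Let $\delta\le1$, $\varepsilon=2^{-j}\delta$ and $Q=[0,T]^d$. As in [7], decompose according to the almost surely unique maximiser $s$ of $Z$ on $Q\cap\varepsilon\mathbb Z^d$. This gives
$$\mathbb E\max_{Q\cap\delta\mathbb Z^d}e^Z=\sum_{s\in Q\cap\varepsilon\mathbb Z^d}\mathbb E\Big[\max_{(Q\cap\delta\mathbb Z^d)-s}e^Z\;;\;Z\le0\text{ on }(Q-s)\cap\varepsilon\mathbb Z^d\Big].$$
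Each integrand lies in $[0,1]$. Within each of the finitely many classes of $s$ modulo $\delta\mathbb Z^d$, the summand converges as $\operatorname{dist}(s,\partial Q)\to\infty$, by dominated convergence. Divide by $T^d$ and let $T\to\infty$:
$$\mathcal H^\delta=\varepsilon^{-d}\,\mathbb E\Big[\sup_{\delta(\mathbb Z^d+U_j)}e^Z\;;\;Z\le0\text{ on }\varepsilon\mathbb Z^d\Big].$$
Here $U_j$ is uniform on $2^{-j}\mathbb Z^d\cap[0,1)^d$ and independent of $Z$. With equal meshes, the same formula reads
$$\mathcal H^\varepsilon=\varepsilon^{-d}\,\mathbb P(Z\le0\text{ on }\varepsilon\mathbb Z^d).$$

Put $b(t)=\delta^H|t|^{2H}/\sqrt2$, so that $Z(\delta t)=-\sqrt2\,\delta^H\big(b(t)-S_\delta B(t)\big)$. Let $b_j$ equal $b$ on $2^{-j}\mathbb Z^d$ and $\infty$ elsewhere. Dividing the last two formulas gives
$$\frac{\mathcal H^\delta}{\mathcal H^{\varepsilon}}=\mathbb E\exp\big(-\sqrt2\,\delta^H\,m(b_j-f_j,U_j)\big),\tag{10}$$
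where $f_j\sim\mu_{b_j}$ is independent of $U_j$.

*Step 2: removing the fine lattice.* By Lemmas 8 and 9, Lemma 11 applies to $G=b_j-f_j$, uniformly in $j$ and $\delta$. Use $|1-e^{-x}-x|\le x^2/2$ for $x\ge0$ in (10), and note that $b_j=b$ on $\mathbb Z^d+U_j$. We get
$$\Big|\frac{1-\mathcal H^\delta/\mathcal H^\varepsilon}{\sqrt2\,\delta^H}-\mathbb E\,m_R(b-f_j,U_j)\Big|\le C\big(\delta^H+R^{-H/3}\big).$$

Let $j\to\infty$. Then $\mathcal H^\varepsilon\to\mathcal H$. By (9), $(f_j,U_j)$ converges in law to an independent pair $(f,U)$ with $f\sim\mu_b$. The map $(f,u)\mapsto m_R(b-f,u)$ is continuous wherever $\mathbb Z^d+u$ misses the sphere $|t|=R$. The variables $m_R(b-f_j,U_j)$ are bounded in $L^2$, so their means converge. Hence
$$\Big|\frac{\mathcal H-\mathcal H^\delta}{\sqrt2\,\mathcal H\,\delta^H}-\mathbb E\,m_R(b-f,U)\Big|\le C\big(\delta^H+R^{-H/3}\big).\tag{11}$$

*Step 3: removing the drift.* For small $\delta$, apply Theorem 10 to the walls $b$ and $0$, with radius $\delta^{-1/6}$ and $\eta=\delta^{2H/3}$. It gives a coupling, which we take independent of $U$, with $\mathbb E\|f+\mathcal R\|\le C\delta^c$. Since $H+\kappa<1$,
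$$|m_R(b-f,U)-m_R(\mathcal R,U)|\le\delta^HR^2+R\,\|f+\mathcal R\|.$$
Lemma 11 also gives $|\mathbb E\,m_R(\mathcal R,U)-\beta|\le CR^{-H/3}$. Combining these bounds with (11),
$$\Big|\frac{\mathcal H-\mathcal H^\delta}{\sqrt2\,\mathcal H\,\delta^H}-\beta\Big|\le C\big(R^{-H/3}+R^2\delta^{c}\big).$$
Take $R=\delta^{-c/4}$. ∎

## 5. The field near its maximum

Let $\tau_j$ be the maximiser of $B$ on $D_j=D\cap2^{-j}\mathbb Z^d$. Define $X_{r,j}$ like $X_r$, with $\tau_j$ in place of $\tau$.

Almost surely $\tau_j\to\tau$, so $X_{r,j}\to X_r$ locally uniformly. Moreover, $B$ is locally Hölder of order $H-\kappa/2$ and $\|B\|_{\kappa/2}<\infty$. Hence $\sup_j\|X_{r,j}\|_{\kappa/2}<\infty$, and the convergence holds in $\mathbb B_\kappa$.

Given $\tau_j=x$, the field $X_{r,j}$ has law $\mu_b$, where $b=0$ on $(D_j-x)/r$ and $b=\infty$ elsewhere. This follows from stationarity of increments and scaling, and is also used in [11]. Lemmas 8 and 9 and Fatou's lemma now give
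$$\mathbb E\|X_r\|^2\le C,\tag{12}$$
$$\mathbb P\big(B(t)>B(\tau)-x\text{ for some }t\in D\text{ with }|t-\tau|>r\big)\le Cxr^{-H}.\tag{13}$$

Next we show that the maximiser avoids the boundary:
$$\mathbb P\big(\operatorname{dist}(\tau,\partial D)<r\big)\le Cr^{(1-H)/2}.\tag{14}$$
We may assume $r<1/4$. Put $D'=[2r,1-2r]^d$. By scaling and stationarity of increments,
$$\mathbb E\Big(\max_DB-\max_{D'}B\Big)=\big(1-(1-4r)^H\big)\,\mathbb E\max_DB\le Cr.$$
On the event in (14), every point of $D'$ is at distance more than $r$ from $\tau$. Markov's inequality and (13) bound its probability by $Cr/x+Cxr^{-H}$. Take $x=r^{(1+H)/2}$.

**Proof of Theorem 2(b).** Suppose $x\in D_j$ and $\operatorname{dist}(x,\partial D)\ge\sqrt r$. Then $(D_j-x)/r$ agrees with the lattice $r^{-1}2^{-j}\mathbb Z^d$ on the ball of radius $r^{-1/2}$. By Theorem 10 and (9), the law of $X_{r,j}$ given $\tau_j=x$ is within $Cr^{\kappa/16}+o(1)$ of $\mu_0$ as $j\to\infty$, uniformly in such $x$. For the remaining $x$, the distance is at most $C$ by Lemma 8.

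Couple conditionally on $\tau_j$ and use (14). This gives fields $f_j\sim\mu_0$, each independent of $\tau_j$, with
$$\limsup_{j\to\infty}\mathbb E\|X_{r,j}-f_j\|\le Cr^c.$$
The triples $(\tau_j,X_{r,j},f_j)$ are tight. Any limit point is the required coupling. ∎

**Proof of Theorem 2(c).** Let $G_n=-X_{1/n}$ on $n(D-\tau)$ and $G_n=\infty$ elsewhere. Then $\Delta_n=m(G_n,-n\tau)$.

Some point of $D\cap n^{-1}\mathbb Z^d$ lies within $\sqrt d/n$ of $\tau$. So (12) and (13) show that Lemma 11 applies to $(G_n,-n\tau)$. It also applies to $(\mathcal R,-n\tau)$, where $\mathcal R$ is coupled as in part (b).

If $\operatorname{dist}(\tau,\partial D)\ge R/n$, the two values of $m_R$ differ by at most $R\|X_{1/n}+\mathcal R\|$. On the complementary event, use (14) and Cauchy–Schwarz. We obtain
$$\mathbb E|\Delta_n-m(\mathcal R,-n\tau)|\le C\big(R^{-H/3}+Rn^{-c}+(R/n)^{c}\big).$$
If $R$ is a small power of $n$, the right side is at most $Cn^{-c}$.

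It remains to replace $-n\tau$ by $U$. Let $\tau^v$ be the maximiser on $D+v$, which has the law of $\tau+v$. If both $\tau$ and $\tau^v$ are at distance at least $|v|$ from the boundaries of their cubes, then each lies in the other cube, and they coincide. By (14), the laws of $\tau$ and $\tau+v$ are within $C|v|^c$ in total variation.

Averaging over $v\in[0,1/n)^d$ shows that $-n\tau$ modulo $\mathbb Z^d$ is within $Cn^{-c}$ of uniform in total variation. Take a maximal coupling with $U$, independently of $\mathcal R$. Since $0\le m(\mathcal R,u)\le C\|\mathcal R\|$ for all $u$, this replacement costs at most $Cn^{-c}$ in $L^1$. ∎

## 6. Persistence

Let $b$ be a regular wall that equals $\infty$ for $|t|>2$. Let $b_-$ equal $b$ for $|t|\le1$ and $\infty$ elsewhere. Put
$$g(b)=\frac{\mathbb P(B\le b)}{\mathbb P(B\le b_-)}.$$

**Lemma 12.** We have $g(b)\ge c$. If two such walls satisfy (8) with $R\ge2$ and $\eta\le1$, then
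$$|g(b)-g(b')|\le C\sqrt\epsilon,\qquad\text{where }\epsilon=R^{-\kappa/8}+(\eta R^H)^{1/2}.$$

*Proof.* Let $\Sigma=\{1<|t|\le2\}$. By Lemma 8, there is a constant $M$ with $\mu_{b_-}(\|f\|\le M)\ge\frac12$. By (4), there is a constant $y$ with $y\phi\ge M\omega_\kappa$ on $\Sigma$.

On the event $\{B\le b_-,\ \|B\|\le M\}$ we have $B-y\phi\le b$ and $\xi\ge-2M$. By (5),
$$\mathbb P(B\le b)=\mathbb E\big[e^{y\xi-y^2\mathbb E\xi^2/2}\,;\,B-y\phi\le b\big]\ge c\,\mathbb P(B\le b_-).$$

For the second claim, use Theorem 10 to couple $f\sim\mu_{b_-}$ and $f'\sim\mu_{b'_-}$ with $\mathbb E\sup_\Sigma|f-f'|\le C\epsilon$. Lemma 9, applied to $b$, gives
$$\mathbb P(f\le b-x\text{ on }\Sigma)\ge g(b)-Cx.$$
On this event, $f'\le b'$ on $\Sigma$ unless $\eta+\sup_\Sigma|f-f'|>x$. Since $\eta\le\epsilon$, Markov's inequality yields
$$g(b')\ge g(b)-Cx-C\epsilon/x.$$
Take $x=\sqrt\epsilon$, and then exchange $b$ and $b'$. ∎

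**Proof of Theorem 3.** Let $p(T)$ be the probability in the theorem. For $\lambda\in[1,2]$, let $b_T$ equal $T^{-H}$ on $\mathcal C\cap\{|t|\le\lambda\}$ and $\infty$ elsewhere. This wall is regular, because centred Gaussian small-ball probabilities are positive. By scaling,
$$g(b_T)=p(\lambda T)/p(T).$$

For $T'\ge T\ge4$, apply Lemma 12 to $b_T$ and $b_{T'}$, with $\eta=T^{-H}$ and $R=\sqrt T$. It shows that there is a limit $\gamma(\lambda)\in[c,1]$ with
$$\frac{p(\lambda T)}{p(T)}=\gamma(\lambda)+O(T^{-c})\quad\text{uniformly in }\lambda\in[1,2].\tag{15}$$
The function $\gamma$ is nonincreasing, and $\gamma(\lambda\lambda')=\gamma(\lambda)\gamma(\lambda')$ whenever $\lambda\lambda'\le2$. Hence $\gamma(\lambda)=\lambda^{-\theta}$ for some $\theta\ge0$.

Put $L(T)=\log(T^\theta p(T))$. By (15), $|L(\lambda T)-L(T)|\le CT^{-c}$ for $\lambda\in[1,2]$. Summing over dyadic scales shows that $L(T)$ converges to a finite limit at rate $O(T^{-c})$. This is the asymptotic formula.

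Finally, let $b$ equal $1$ on $\mathcal C$ and $\infty$ elsewhere. By Theorem 10, the conditioned law in Theorem 3 is within $CT^{-\kappa/8}$ of $\mu_b$. ∎

**Proof of Theorem 4.** Here constants depend on $\Xi$. Normalise the variance to $1$, and write the covariance as $r(x)=\int e^{i\lambda x}\rho(\lambda)\,d\lambda$. Take $H>a_2$, and redefine
$$\mathbb T=(0,\infty),\qquad B(t)=t^H\,\Xi(\log t),\qquad\xi=B(1).$$
Lemma 6, Lemmas 7–9, Theorem 10, the regularity of $b^R$ and Lemma 12 use only the following facts:

- continuity and $H$-self-similarity, with $K(t,t)=|t|^{2H}$;
- invertibility of the matrices $K_F$;
- property (4);
- the inequality of Lemma 5 for some $\kappa_0\in(0,H)$.

They use neither $H<1$ nor stationarity of increments. The only change is that $h_k$ now involves the single point $2^k$.

The first two facts are clear. Property (4) holds because $\phi(t)=t^Hr(\log t)$ and $H>a_2$.

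For the last fact, the bound on $\rho'/\rho$ gives
$$|\rho(\lambda+i\sigma)-\rho(\lambda)|\le\tfrac12\rho(\lambda)\quad\text{for all real }\lambda\text{ and small }|\sigma|.$$
Also $\rho(\lambda)\to0$ as $|\lambda|\to\infty$, since $\rho$ is integrable and $\log\rho$ is Lipschitz. Shifting the contour yields $e^{\sigma x}r(x)=\int e^{i\lambda x}\rho(\lambda+i\sigma)\,d\lambda$. Therefore
$$q_\sigma(a,a')=\int\hat a(\lambda)\,\overline{\hat a'(\lambda)}\,\rho(\lambda+i\sigma)\,d\lambda,\qquad\hat a(\lambda)=\sum_ta_t\,t^{H+i\lambda}.$$
The inequality of Lemma 5 follows by Cauchy–Schwarz.

Now put $p(T)=\mathbb P(\Xi\le\ell\text{ on }[0,\log T])$. For $\lambda\in[1,2]$, let $b_T(t)=\ell t^H$ on $[1/T,\lambda]$ and $b_T=\infty$ elsewhere. This wall is regular, since it is infinite outside an annulus. By stationarity, $g(b_T)=p(\lambda T)/p(T)$.

For $T'\ge T\ge2$, the walls $b_T$ and $b_{T'}$ satisfy (8) with $R=T$ and $\eta=0$. So (15) holds again. The rest of the proof of Theorem 3 gives the claim, with $S=\log T$. ∎
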